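# Categorical local Langlands for $\mathrm{GL}_n$ with integral coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the categorical local Langlands conjecture of Fargues and Scholze for $\mathrm{GL}_n$ over a $p$-adic field. The equivalence holds over the whole stack of $L$-parameters, with integral coefficients, for every prime $\ell\neq p$.

## 1. Introduction

Let $E$ be a finite extension of $\mathbb Q_p$ with residue field $\mathbb F_q$, let $\ell\neq p$, and let $G=\mathrm{GL}_n$, which we identify with its dual group. Fargues and Scholze [FS] predict that the local Langlands correspondence comes from an equivalence of categories, and that this equivalence exists integrally.

Let $\mathbb O$ be the ring of integers of $\mathbb Q_\ell^{\rm nr}(\sqrt q)$, and fix a nontrivial smooth character $\psi\colon E\to\mathbb O^\times$. Let $\mathrm{Bun}_n$ be the stack of rank $n$ bundles on the Fargues–Fontaine curve, and let $\mathrm{Par}_n=Z^1/G$ be the stack of $L$-parameters. The Whittaker sheaf $\mathcal W$ is the Gelfand–Graev representation, extended by zero from the trivial bundle. The spectral action gives a functor
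$$a\colon \mathrm{IndPerf}^{\rm qc}(\mathrm{Par}_n)\to D(\mathrm{Bun}_n),\qquad F\mapsto F*\mathcal W.$$
Its right adjoint $c$ preserves colimits and is linear over $\mathrm{Perf}(\mathrm{Par}_n)$.

**Conjecture 1.1** ([FS, I.10.2]). *The functor $a$ is fully faithful, and $c$ restricts to an equivalence*
$$D(\mathrm{Bun}_n,\mathbb O)^\omega\simeq \mathrm{Coh}^{\rm qc}_{\rm Nilp}(\mathrm{Par}_n).$$

The case of tori is [Zou1]. Anschütz–Le Bras [ALB1] and Nguyen [Ngu] studied the spectral action for $\mathrm{GL}_n$ at irreducible and at sufficiently generic parameters. Zou [Zou2] proved the integral conjecture on the open locus of parameters of Langlands–Shahidi type, where the Harder–Narasimhan strata do not interact.

With $\overline{\mathbb Q}_\ell$-coefficients, Hansen and Mann [HM] deduce the whole conjecture from a compatibility of $c$ with Eisenstein series, which is ongoing work with Hamann. Castro [Cas] draws consequences of this compatibility at generic parameters. Zhu [Zhu2] treats tame parameters for a schematic version of the automorphic category. That category is compared with $D(\mathrm{Bun}_G)$ in [GHILZ], where linearity of the comparison remains a conjecture.

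Modulo $\ell$ there are further difficulties. The stack $\mathrm{Par}_n$ can be non-reduced and has infinite cohomological dimension. Cuspidal representations need not be supercuspidal, and the condition on singular support is no longer automatic.

**Theorem 1.2** (Theorems 6.6 and 7.1). *Conjecture 1.1 holds for all $n$, $E$ and $\ell\ne p$. Hence, with coefficients in $\mathbb O$, $\overline{\mathbb F}_\ell$ or $\overline{\mathbb Q}_\ell$, there is a $\mathrm{Perf}(\mathrm{Par}_n)$-linear equivalence*
$$\mathrm{IndCoh}^{\rm qc}_{\rm Nilp}(\mathrm{Par}_n)\simeq D(\mathrm{Bun}_n)$$
*sending $\mathcal O$ to $\mathcal W$.*

Applications are collected in Section 8.

### Structure of the proof

We work over a field and induct on $n$. Let $\varphi$ be a family of irreducible parameters of rank $r<n$, let $A^d$ be the corresponding sheaf in degree $d$ on $\mathrm{Bun}_r$, and put $s=n-r$. The stack of parameters with a quotient $\varphi$ is the Proj of a graded algebra $\mathcal R$ on $\mathrm{Par}_n$. We compute the action of $\mathcal R$ on $\mathcal W$ exactly (Theorem 4.5):
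$$\mathcal R_d*\mathcal W\to \mathrm{Eis}(A^d\boxtimes\mathcal W)\to \mathrm{Eis}(\mathcal W\boxtimes A^d)[2d].$$

The third term disappears when we apply $c$ and pass to Proj. Its Whittaker coefficients cost $d$ cohomological degrees, and the failure of linear reductivity costs $(1-1/s)d$ more, so the shift by $2d$ dominates.

A support argument then shows that $c(\mathcal W)/\mathcal O$ has only positive weights along the Levi subgroup. By symmetry it has only negative weights, so it vanishes. Full faithfulness and coherence of $c$ follow from the same triangle. Essential surjectivity follows from cohomological bounds that are uniform over the strata.

Several tools are adapted from earlier work:

- The Fourier construction and the averaging functors are those of Laumon [Lau] and Frenkel–Gaitsgory–Vilonen [FGV2]. Anschütz and Le Bras brought Fourier transforms and averaging to this setting [ALB1, ALB2].
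- Lemma 3.4 is the geometric Casselman–Shalika formula [FGV1, NP, BGMRR].
- Theorems 4.4 and 4.5 use ideas from Rankin–Selberg theory [JPSS, Lys].
- Lemmas 3.2 and 3.6 are inspired by the Plücker relations and Zastava spaces of [BG, Ras].

### Notations and conventions

Categories are $\infty$-categories and functors are derived. In Sections 2–6 the coefficients are $k=\overline{\mathbb F}_\ell$ or $\overline{\mathbb Q}_\ell$, unless stated otherwise.

As in [HHS], we use the étale realization of the six-functor formalism of [Sch]. It satisfies excision and recovers $D_{\rm lis}$ on $\mathrm{Bun}_n$. "Integration" means $!$-pushforward. We omit Tate twists and unramified twists where they play no role. A local system on a smooth diamond of dimension $m$ has $R\Gamma_c$ in degrees $\le 2m$.

We write $V$ for the standard representation and $U*B=T_UB$, normalized so that $T_V$ raises degrees by one. Divided powers are denoted $\Gamma^m$. Standard facts on Weyl modules, tilting modules and Schur algebras are in [Jan, Don].

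Fix an open subgroup of wild inertia that is normal in $W_E$. In every rank we pass to the direct summand of parameters trivial on it, which we call the *level*. Geometric identities are proved for the full Whittaker sheaf and then projected to this summand. Let $W^0$ be a discretization of the corresponding quotient of $W_E$.

Besides the foundations in [FS], we use the following results.

**(A)** [FS, VIII.5]. $\mathrm{IndPerf}(\mathrm{Par}_n)$ is the category of $\mathcal O(Z^1)$-modules in $\mathrm{IndPerf}(BG)$. This algebra has a good filtration. It is the sifted colimit of the algebras $\mathcal O(G^m)$ over homomorphisms $F_m\to W^0$ from free groups.

**(B)** [HHS]. The functor $\mathrm{Eis}=\mathrm{Eis}_!$ preserves compact objects. Its right adjoint $\mathrm{CT}_*$ equals $\mathrm{CT}_!$ for the opposite parabolic, and preserves compactness on each component. Bernstein–Zelevinsky duality $\mathbb D$ exchanges the Eisenstein series of opposite parabolics. The renormalized functors $i_{b!}^{\rm ren}$ and $i_{b\sharp}^{\rm ren}$, the latter left adjoint to $i_b^{{\rm ren}*}$, are Eisenstein series from a semistable locus. Cuspidal sheaves, those killed by all proper constant terms, are supported on the semistable locus.

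**(C)** [Zou2, Theorem 4.3]. The functor $a$ is an equivalence over the irreducible locus, where $\mathrm{Coh}_{\rm Nilp}=\mathrm{Perf}$.

**(D)** At the fixed level, $\mathcal W$ is compact and $\mathrm{Whit}:=\mathrm{Hom}(\mathcal W,-)$ is the twisted Jacquet functor on the stalk at the trivial bundle. Thus $\mathbb D\mathcal W\cong\mathcal W$ [Hel; DHKM2, §5; Han, Appendix A]. The representations of $G_b(E)$ of this level have a finitely generated projective generator, by compatibility with classical local Langlands [HKW]. Hom complexes between compact sheaves are bounded, with cohomology finitely generated over $\mathcal O(Z^1)^G$ [FS, VII.7; DHKM1].

## 2. Sheaves on the stack of $L$-parameters

Write $F\mapsto\bar F$ for the functor $\mathrm{IndPerf}(\mathrm{Par}_n)\to\mathrm{QCoh}(\mathrm{Par}_n)$. In characteristic $\ell$ it need not be conservative. Give the source the $t$-structure generated by the representations of $G$.

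**Lemma 2.1.** *Over $k$ or $\mathbb O$, this functor is $t$-exact and is an equivalence on bounded below objects. In particular, $F$ is connective if and only if $\bar F$ is.*

*Proof.* The complex underlying $\bar F$ is $\mathrm{Hom}(\mathcal O,F\otimes\mathcal O(G))$. This gives $t$-exactness, and shows that the right adjoint is fully faithful on bounded below objects.

Suppose $F\ge0$ and $\bar F=0$. Any map $U\to F$ dies after tensoring the target with $\mathcal O(G)$, hence after precomposing with some surjection of representations $U'\to U$. Precomposition is injective on $H^0$ because $F\geq 0$. So $F\ge1$, and inductively $F=0$. ∎

We use this to regard coherent complexes as objects of $\mathrm{IndPerf}$.

Say that a complex of representations has *tilting degree* $\le g$ if it is built by extensions and retracts from objects $T[-i]$ with $T$ tilting and $i\le g$. Tilting degrees add under tensor products. By (A), such a complex has cohomology on $\mathrm{Par}$ in degrees $\le g$.

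**Lemma 2.2.** *A representation of $\mathrm{GL}_s$ that is polynomial of degree $m$, in $V$ or in $V^\vee$, has tilting degree $\le(1-1/s)m$.*

*Proof.* It has a finite left resolution by summands of sums of modules $\Gamma^{m_1}V\otimes\dots\otimes\Gamma^{m_s}V$. So it suffices to treat $\Gamma^mV$. The Koszul complex builds $\Gamma^mV$ from the objects $\Gamma^{m-j}V\otimes\Lambda^jV[1-j]$ with $1\le j\le s$. Since $j-1\le(1-1/s)j$, induction applies. ∎

**Lemma 2.3.** *Let $A$ be the ring of functions on tuples of $n\times n$ matrices over $k$ or $\mathbb O$, and let $H$ be a finitely generated equivariant $A$-module. Then $\bigoplus_iH^i(G,H)$ is finitely generated over the noetherian ring $A^G$. Over $\overline{\mathbb F}_\ell$, the module $\mathrm{St}\otimes\mathrm{St}^\vee\otimes H$ has no higher cohomology for every sufficiently large Steinberg module $\mathrm{St}$.*

*Proof.* Apply the graded syzygy theorem to a Rees module of $H$. It shows that $H$ is a finite extension of objects $U\otimes A[i]$ with $i\ge0$. The ring $A$ has a good filtration, each $U$ has a finite resolution by modules with good filtration, and $\mathrm{St}\otimes U$ has a good filtration for large $\mathrm{St}$. Both claims follow, using finite generation of modules of covariants. ∎

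**Lemma 2.4.** *A coherent complex $F$ has nilpotent singular support if and only if $\mathrm{End}(F)$ is bounded. In that case $\mathrm{Hom}(F,F')$ is bounded for every coherent $F'$.*

*Proof.* By [FS, VIII.2], $H=\mathrm{Ext}^*_{Z^1}(F,F')$ is a finitely generated graded module on the scheme of pairs $(\varrho,\ \xi\colon\varrho\to\varrho(1))$. Its support lies in the singular support of $F$, with equality if $F'=F$.

If $\xi$ is nilpotent, the filtration by the $\ker\xi^i$ degenerates $(\varrho,\xi)$ to a pair with $\xi=0$. So when $F$ has nilpotent singular support, invariants of positive degree in $\xi$ act nilpotently on $H$. By Lemma 2.3, $H^*(G,H)$ is then bounded, and so is $\mathrm{Hom}(F,F')$.

Conversely, take $F'=F$. The coefficients of the characteristic polynomial of $\xi$ are central classes in the multiplicative spectral sequence $H^*(G,H)\Rightarrow H^*\mathrm{End}(F)$. It has finitely many columns, and only one in characteristic zero. So suitable powers of these classes survive. If $\mathrm{End}(F)$ is bounded, they are nilpotent. ∎

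By Clifford theory, the irreducible locus of $\mathrm{Par}_r$ is a finite union of connected components $\mathrm{Spec}\,S\times B\mathbb G_m$, with $S$ finite over $k[t^{\pm1}]$. The universal parameter on such a component is $\varphi\otimes\mathcal O(1)$. Here $\varphi$ is a smooth representation on $S^r$, induced from the twist of a fixed representation by a universal character. This description gives
$$H_0(W^0,\varphi\otimes_k\varphi^\vee)=S\quad\text{as an }S\otimes S\text{-module}.\tag{2.1}$$
Fix such a component with $r\le n$, and put $A^d=\mathcal O(d)*\mathcal W\in D(\mathrm{Bun}_r)$.

Let $\mathcal R=\bigoplus_{d\geq0}\mathcal R_d$ be the colimit over $BW^0$ of the commutative $S$-algebra $\mathrm{Sym}_S(V\otimes\varphi^\vee)$ in $\mathrm{IndPerf}(\mathrm{Par}_n)$. It is the derived symmetric algebra on the homology of $V\otimes\varphi^\vee$. Explicitly,
$$\mathcal R_d=\Big|\mathrm{Sym}^d\bigoplus_{(W^0)^\bullet}V\otimes\varphi^\vee\Big|=\operatorname*{colim}_{I\to J}\ C_*\big((W^0)^J,\mathrm{Sym}^I(V\otimes\varphi^\vee)\big).\tag{2.2}$$
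In the last term, $I$ and $J$ are finite sets with positive integer weights of sum $d$, maps are surjections that add weights, and $\mathrm{Sym}^I=\bigotimes_{i\in I}\mathrm{Sym}^{m_i}$. The colimit is over twisted arrows, using multiplication in $I$ and diagonals in $J$. To check (2.2), replace $BW^0$ by any space over it. Both expressions commute with sifted colimits in that space, and they agree on finite sets by the Yoneda lemma.

Now let $r<n$, $s=n-r$ and $M=\mathrm{GL}_r\times\mathrm{GL}_s$, and write $V|_M=V_1\oplus V_2$. *Weights* refer to the centre of $\mathrm{GL}_r$. Let
$$\iota\colon \mathrm{Par}_S=\mathrm{Spec}\,S\times B\mathbb G_m\times\mathrm{Par}_s\to\mathrm{Par}_n$$
be the direct sum map.

Put $\mathfrak a=\mathrm{Sym}(\Lambda^rV)$, with $\mathfrak a_j$ in degree $rj$, and put $N=\binom nr$. Maximal minors give a map $\mathfrak a\to\mathcal R$. The *saturation* of a graded $\mathfrak a$-module $H$ is $\operatorname{colim}_m\mathrm{Hom}_{\mathfrak a}(\mathfrak a_{\ge m},H)$. Since $\mathfrak a_{\geq m}$ has a linear resolution, the degree $d$ part of the $m$-th term is an extension of objects
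$$U_{m,i}^\vee\otimes H_e[-i],\qquad e=d+r(m+i),\quad 0\le i<N,\tag{2.3}$$
where $U_{m,i}$ is polynomial of degree $e-d$.

Let $\mathcal G_d\in\mathrm{IndPerf}(\mathrm{Par}_n)$ be the degree $d$ part of the saturation of $\mathcal R$. As $\varphi$ is irreducible, $\mathrm{Proj}\,\mathcal R$ classifies surjections $V\to\varphi$ up to scalar. It is proper over $\mathrm{Par}_n$, since $t^{\pm1}$ satisfy monic equations coming from a power of Frobenius. The complex $\bar{\mathcal G}_d$ is the direct image of $\mathcal O(d)$. So it has coherent cohomology in degrees $<N$, and $H^0\bar{\mathcal R}_d\to H^0\bar{\mathcal G}_d$ is onto for large $d$.

Let $\mathcal P$ be the symmetric monoidal category of saturated graded $\mathcal R$-modules, and let $p_S^*\colon\mathrm{IndPerf}(\mathrm{Par}_n)\to\mathcal P$ be the natural functor. Let
$$P'=\mathrm{Hom}(V_1,V_2)\rtimes(\mathbb G_m\times\mathrm{GL}_s)$$
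be the stabilizer of a surjection $V\to k^r$ up to scalar. Saturating $\mathrm{Sym}(V\otimes k^r)$ amounts to restricting to the orbit of this surjection. Hence $\mathcal P$ is the category of modules over an algebra in $\mathrm{IndPerf}(BP')$. The functor $\iota^*$ factors through $\mathcal P$.

**Lemma 2.5.**

1. *If $U\in\mathrm{Rep}(P')$ has weights $\ge0$, then $\mathrm{Hom}_{\mathcal P}(1,U)\to R\Gamma(\mathrm{Par}_S,U)$ is an isomorphism.*
2. *Suppose $\mathrm{Hom}(U,F\otimes\mathcal G_d)=0$ for all large $d$ and all tilting $U\in\mathrm{Rep}(G)$ of weights $\le d$. Then $\iota^*F$ has weights $>0$. If moreover $\iota^*F=0$, then $p_S^*F=0$.*

*Proof.* (1) By (A), the algebra defining $\mathcal P$ is the colimit of the analogous algebras for the free groups $F_m\to W^0$. For $F_m$, it is the ring of functions on the smooth $S$-scheme of $m$-tuples in $G$ that preserve $V_2$ and act on the quotient as prescribed by $\varphi$. This ring has weights $\ge0$, with weight zero part $S\otimes\mathcal O(\mathrm{GL}_s^m)$. Higher cochains of the unipotent radical of $P'$ only add positive weights. This proves the claim for $F_m$. Pass to the colimit, using (A) for $\mathrm{GL}_s$.

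(2) The hypothesis says that $\mathrm{Hom}_{\mathcal P}(1,p_S^*F\otimes U^\vee(d))=0$. By tilting resolutions, this extends to all $U$ of weights $\le d$. It extends to all $d$ by descending induction, using the Koszul complex of $\Lambda^rV\to\mathcal O(r)$.

The thick subcategory generated by these $U^\vee(d)$ is closed under tensor products. It contains $\mathcal O(1)$, all $\Lambda^jV$, and $\det V_2^{-1}$. It therefore contains all $\Lambda^jV_2$, and hence every representation of weights $\ge0$. So $p_S^*F$ is right orthogonal to the objects of weight $\le0$.

By (1), there are no maps from lower to higher weights. Thus $p_S^*F$ lies in the subcategory generated by weights $>0$. If it lies in the one generated by weights $\ge w$, then (1) shows that maps to it from objects of weight $w$ can be computed after applying $\iota^*$. If $\iota^*F=0$, we can therefore increase $w$ indefinitely, and $p_S^*F=0$. ∎

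**Lemma 2.6.** *If $F\in\mathrm{IndPerf}(\mathrm{Par}_n)$ vanishes on the irreducible locus and $p_S^*F=0$ for all $S$ with $r<n$, then $F=0$.*

*Proof.* Let $\varrho$ be a reducible parameter over an algebraically closed extension of $k$. Its automorphism group is the unit group of an algebra, so it is smooth and connected. A Borel subgroup $H$ fixes a line in $\mathrm{Hom}(\varrho,\varphi_x)$, where $\varphi_x$ is an irreducible quotient of $\varrho$. Hence pullback along $y\colon BH\to\mathrm{Par}_n$ factors through some $p_S^*$.

By the projection formula, $F\otimes y_*(-)=0$. By Kempf vanishing and field extension, $F$ therefore kills the direct image of every sheaf on every residual gerbe.

Consider a coherent sheaf on an integral closed substack. It maps to the direct image of its restriction to the generic gerbe. The cone is bounded, and its cohomology sheaves are unions of coherent sheaves of smaller support. Noetherian induction and Lemma 2.1 show that $F$ kills every coherent sheaf, in particular $\mathcal O$. ∎

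## 3. Eisenstein series and Whittaker coefficients

In $\mathrm{Eis}(B_1\boxtimes B_2)$, the sheaf $B_1$ lives on the subbundle. Write $U_\nu$ for the weight $\nu$ part of $U|_M$. The next lemma is well known; compare [FS, IX.7] and [Ham].

**Lemma 3.1.** *For $U\in\mathrm{Rep}(G^I)$, the sheaf $T_U\mathrm{Eis}(B)$ has a finite filtration with graded pieces $\mathrm{Eis}(T_{U_\nu}B)$, in which larger $\nu$ occur as quotients. The filtration is natural in $U$ and $B$, is $W_E^I$-equivariant, and is compatible with fusion.*

*Proof.* We integrate over data $\mathcal E_1\subset\mathcal E\dashrightarrow\mathcal E^+$. Stratify by the change $\nu$ in the degree of the saturated subbundle, that is, by semi-infinite orbits. On each stratum, integrate first along the map to the Hecke stack of $M$. This gives the constant term of the Satake sheaf, which is the Satake sheaf of $U_\nu$, compatibly with fusion [FS, VI.7, VI.9]. The normalization of $\mathrm{Eis}$ absorbs the shift and twist [HI, §4]. ∎

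In particular, $\mathrm{Eis}$ commutes with excursion operators. So it respects the level, and the sheaves $A^d$ are cuspidal.

**Lemma 3.2.** *Let $\mathfrak b=\bigoplus_{j\geq 0}\mathfrak b_j$ be an associative algebra in $\mathrm{Rep}(G)$ with $\mathfrak b_0=k$. Suppose that $\mathfrak b_j$ has weights $\le ej$, and let $\mathfrak b^{\rm top}_j$ be its weight $ej$ part. Then $H=\bigoplus_j\mathrm{Eis}(\mathfrak b_j^{\rm top}*B)$ is a $\mathfrak b$-module, and the projection $\mathfrak b*\mathrm{Eis}(B)\to H$ is linear. Moreover, $(k\otimes_{\mathfrak b}H)_j$ is filtered by the sheaves $\mathrm{Eis}\big((k\otimes_{\mathfrak b}\mathfrak b^{\rm top})_{j,\nu}*B\big)$.*

*Proof.* Fix a leg, let $P$ be the parabolic, and consider $L^+P$-equivariant sheaves on $\mathrm{Gr}_G$. Using them as kernels applied to $B$ gives a $\mathrm{Rep}(G)$-linear functor to $D(\mathrm{Bun}_n)$. It sends the unit $\delta$ to $\mathrm{Eis}(B)$. As in Lemma 3.1, its value on a kernel is filtered according to the constant terms of that kernel.

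Consider graded kernels whose $j$-th term vanishes on the orbits $\nu>ej$. Restriction to $\nu=ej$ is a localization, compatible with the action of graded representations satisfying the same bound. So the localization of $\mathfrak b*\delta$ is a $\mathfrak b$-module, and it gives $H$.

The constant term of its bar complex is a simplicial object of $\mathrm{Rep}(M)$. As a termwise quotient of the bar complex of $\mathfrak b$, it is the bar complex of $\mathfrak b^{\rm top}$. ∎

We need two cases. For $\mathfrak b=\Lambda V$ we have $k\otimes_{\mathfrak b}\mathfrak b^{\rm top}=\bigoplus_m\Gamma^mV_2[m]$. Thus
$$\mathrm{Eis}(\Gamma^mV_2*B)\ \text{ is an extension of the }\ \Gamma^{m-i}V*\mathrm{Eis}(\Lambda^iV_1*B)[-i],\quad 0\le i\le r.\tag{3.1}$$
For $\mathfrak b=\mathfrak a$, the complex $k\otimes_{\mathfrak a}\mathfrak a^{\rm top}$ vanishes for $j\ge N$. By self-duality of the Koszul complex, $\mathrm{Hom}_{\mathfrak a}(k,H)$ vanishes for $j\geq0$. Thus
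$$\textstyle\bigoplus_{j\ge0}\mathrm{Eis}(\det V_1^{\,j}*B)\ \text{ agrees with its saturation for all } j\ge0.\tag{3.2}$$

A *type* is a tuple $\lambda=(D_1,\dots,D_n)$ of effective divisors. Put $|\lambda|=\sum D_i$. Let $\mathrm{Bun}_N^\lambda$ classify bundles with a full flag and isomorphisms $\mathrm{gr}_i\cong\mathcal O(D_i)$. Its dimension is $2\rho(\lambda)=\sum_{i<j}\deg(D_j-D_i)$.

Call $\lambda$ *dominant* if $D_1\le\dots\le D_n$. Consecutive graded pieces then give extensions of $\mathcal O$ by $\mathcal O$, that is, $E$-torsors. Applying $\psi$ to their sum gives a local system $\psi_\lambda$. For a flagged bundle $J$ of type $0$ we write $\psi_J$. At each point of $|\lambda|$ the multiplicities form a partition, and $\Delta_\lambda$ denotes the tensor product of the corresponding Weyl modules, placed at these points.

Let $\pi\colon\mathrm{Bun}'_n\to\mathrm{Bun}_n$ classify bundles with a nonzero section. Polynomial Hecke operators act on $D(\mathrm{Bun}'_n)$ and commute with $\pi_!$. Let $P_\lambda$ be the direct image of $\psi_\lambda[2\rho(\lambda)]$ on $\mathrm{Bun}_n'$, so that $\pi_!P_0=\mathcal W$. For $B$ on $\mathrm{Bun}_n$ or $\mathrm{Bun}'_n$, put
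$$\mathrm{Whit}_\lambda(B)=R\Gamma_c(\mathrm{Bun}_N^\lambda,\psi_\lambda^{-1}\otimes B)[2\rho(\lambda)].$$

An inclusion $J\subset\mathcal E$ with torsion cokernel gives $\mathcal E$ a flag of some type $\mu$, by saturation. Let $Y_\mu$ be the space of such $J$ inside the split bundle of type $\mu$, and let $\chi=\psi_J|_{Y_\mu}$. Let $Y_{\mu,\nu}$ be the locus where the elementary divisors of $\mathcal E/J$ are given by the dominant type $\nu$.

**Lemma 3.3.**

1. *$Y_{\mu,\nu}$ has a finite stratification by smooth diamonds of dimension $\rho(\nu)-\rho(\mu)$, and $Y_{\nu,\nu}$ is a point.*
2. *Let $\mathcal S$ be a sheaf on the stack of inclusions $J\subset\mathcal E$ of type $\mu$, pulled back from the stack of their completions along $|\mu|$. The direct image of $\psi_J\otimes\mathcal S$ on $\mathrm{Bun}_N^\mu$ is $\psi_\mu\otimes R\Gamma_c(Y_\mu,\chi\otimes\mathcal S)$ if $\mu$ is dominant, and is zero otherwise.*

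*Proof.* (1) The socle filtration of $\mathcal E/J$ identifies $Y_{\mu,\nu}$ with an open subset of a space of chains of minuscule modifications. Fixing the type of every member of the chain gives iterated affine bundles of the stated dimension. For $\mu=\nu$, only the diagonal lattice occurs.

(2) Split the flag of $\mathcal E$ to high order along $|\mu|$. Such splittings form a torsor under a quotient of $L^+N$, and each determines a diagonal lattice $J_0$. On this torsor we have $\psi_J=\psi_{J_0}\boxtimes\chi$, so the direct image is $\psi_{J_0}\otimes R\Gamma_c(Y_\mu,\chi\otimes\mathcal S)$.

Let $t$ be a uniformizer at a point where $\mu$ has multiplicities $d_i$. Changing the splitting by $u$ multiplies $\psi_{J_0}$ by the character attached to the polar parts of the $t^{d_{i+1}-d_i}u_{i,i+1}$. This character is trivial exactly when $\mu$ is dominant, and then $\psi_{J_0}=\psi_\mu$. Otherwise descent forces the direct image to vanish. ∎

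**Lemma 3.4.** *For dominant $\lambda$ we have $T_{\Delta_\lambda}P_0\cong P_\lambda$. For dominant $\mu\ne\nu$, the cohomology $R\Gamma_c(Y_{\mu,\nu},\chi)$ vanishes in the top degree $2\rho(\nu)-2\rho(\mu)$.*

*Proof.* By Lemma 3.3, $T_UP_0$ is filtered by the sheaves $P_\mu\otimes m_\mu(U)$ for dominant $\mu$, where
$$m_\mu(U)=R\Gamma_c(Y_\mu,\chi\otimes\mathcal S_U)[-2\rho(\mu)].$$
By the same lemma, $m_\mu$ is right $t$-exact for the perverse $t$-structure.

The same computation applies to a minuscule modification of a flagged bundle of any dominant type. There the fibres are affine spaces, and the character is trivial on them when the new type is dominant. So $T_{\Lambda^jV}P_\lambda$ is filtered by the $P_\mu$ prescribed by Pieri's rule. Hence $m_\mu$ is concentrated in degree $0$ on tilting modules, and its Euler characteristic is the coefficient of the Weyl character of $\mu$.

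Since $\Delta_\lambda$ has a finite right resolution by tilting modules, $m_\mu(\Delta_\lambda)$ also lies in degree $0$. It therefore has dimension $\delta_{\lambda\mu}$. The second claim follows because $\Delta_\nu$ is ${}^pH^0$ of the standard sheaf on the Schubert cell. ∎

Transposing the Hecke operator gives $\mathrm{Whit}_\lambda(B)=\mathrm{Whit}(\Delta_\lambda(V^\vee)*B)$ for $B$ on $\mathrm{Bun}_n$. In particular $\mathrm{Whit}_\lambda(A^d)=\Delta_\lambda(\varphi^\vee)$ when $\deg|\lambda|=d$.

For a flat family $\mathcal F$ of coherent sheaves on the curve, let $\mathbf H(\mathcal F)$ be its space of sections and $\mathbf E(\mathcal F)$ its stack of extensions by $\mathcal O$. They pair to $BE$.

**Lemma 3.5.** *Integrating $\psi\langle-,-\rangle$ over either factor gives the delta sheaf at zero on the other, locally on the base and up to shift. Thus the Fourier transform $D(\mathbf E(\mathcal F))\to D(\mathbf H(\mathcal F))$ is an equivalence.*

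*Proof.* First let $\mathcal F$ have positive slopes, counting torsion as positive; compare [ALB2]. Both factors are then separated and smooth, with the homology of a point. A nonzero element of one defines a nonsplit extension of the other by $E$. This extension again has the homology of a point, so its $\psi$-part vanishes.

In general, choose locally an exact sequence $0\to\mathcal F\to\mathcal F_+\to\mathcal T\to0$ with $\mathcal F_+$ positive and $\mathcal T$ torsion. Then $\mathbf H(\mathcal F)$ is the kernel of $\mathbf H(\mathcal F_+)\to\mathbf H(\mathcal T)$, and $\mathbf E(\mathcal F)=\mathbf E(\mathcal F_+)/\mathbf E(\mathcal T)$. Pullback to $\mathbf E(\mathcal F_+)$ is fully faithful. After this pullback, the claims follow from those for $\mathcal F_+$ and $\mathcal T$, by writing the delta sheaf on $\mathbf H(\mathcal T)$ as an integral over $\mathbf E(\mathcal T)$. ∎

**Lemma 3.6.** *The functor $B\mapsto\mathrm{Whit}(\mathrm{Eis}(B\boxtimes A^e))$ on $D(\mathrm{Bun}_s)$ kills $\ker c$, and is zero for $e<0$. If $a$ is fully faithful for $\mathrm{GL}_s$, it sends $T*\mathcal W$ to degrees $\le e$ for every tilting $T$.*

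*Proof.* We integrate $\psi_J^{-1}\otimes B(\mathcal E_2)\otimes A^e(\mathcal E_1)[ne]$ over sequences $0\to\mathcal E_2\to J\to\mathcal E_1\to0$ with $J$ flagged of type $0$. There are none if $e<0$.

For any $j$, such a sequence amounts to flagged bundles $J_j$ and $J/J_j$, maps $\alpha\colon J_j\to\mathcal E_1$ and $\beta\colon\mathcal E_2\to J/J_j$, and an isomorphism $g\colon\mathrm{cone}\,\beta\cong\mathrm{cone}\,\alpha$. In these terms
$$\psi_J=\psi_{J_j}\otimes\psi_{J/J_j}\otimes\psi(\epsilon gv),$$
where $v\colon\mathrm{gr}_{j+1}J\to\mathrm{cone}\,\beta$ and $\epsilon\colon\mathrm{cone}\,\alpha\to\mathrm{gr}_jJ[1]$ are the natural maps.

*Step 1: only the open cell contributes.* Stratify by the ranks of the maps $J_i\to\mathcal E_1$. If $J_r\to\mathcal E_1$ is not injective, choose $j$ such that the rank does not increase at $j$ but increases at $j+1$. Fix $\alpha$, $\beta$ and the isomorphisms induced by $g$ on kernels and cokernels. The remaining choices form a torsor under the stack of extensions of $\mathrm{coker}\,\beta$ by $\ker\alpha$. The character on it is given by the nonzero composite $\ker\alpha\to\mathcal O\to\mathrm{coker}\,\beta$. By Lemma 3.5, this stratum contributes zero.

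*Step 2: stalks on $\mathrm{Div}^e$.* On the open cell take $j=r$. The common cone is a torsion sheaf $\mathcal T$ of length $e$. Fix its divisor $\sum_{i=1}^um_ix_i$. Stratify by the elementary divisors $\nu$ of $\mathcal T$ and by the types $\mu,\mu'$ of $\alpha,\beta^\vee$.

The factor $\psi(\epsilon gv)$ depends only on completions along the divisor. By Lemma 3.3(2), only dominant $\mu,\mu'$ contribute, and their contribution is
$$\mathrm{Whit}_\mu(A^e)\otimes\mathrm{Whit}(\Delta_{\mu'}*B)\otimes R\Gamma_c\big(Z,(\chi\boxtimes\chi\otimes\psi(\epsilon gv))^{-1}\big)[2z].$$
Here $Z$ is an $\mathrm{Aut}(\mathcal T)$-torsor over $Y_{\mu,\nu}\times Y_{\mu',\nu}$, and $2z=ne-2\rho(\mu)-2\rho(\mu')$. This already shows that $\ker c$ is killed.

In rank $r$ we have $2\rho(\nu)=re-\dim\mathrm{Aut}(\mathcal T)$, and similarly in rank $s$. So $Z$ has dimension $z$, and the last factor lies in degrees $\le0$. It is a tensor product of factors indexed by the $x_i$.

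*Step 3: each of these factors lies in degrees $\le-1$.* In the top degree we may let $g$ range over all homomorphisms, since the non-invertible ones form strata of smaller dimension. Integration over $g$ then restricts us to the closed subset of $Y_{\mu,\nu}\times Y_{\mu',\nu}$ on which $g\mapsto\epsilon gv$ is trivial.

The top cohomology of this subset is a quotient of that of the product. By Lemma 3.4, it vanishes unless $\mu=\mu'=\nu$. In that case $v$ and $\epsilon$ both have maximal order, so the closed subset is empty.

*Step 4: conclusion.* For $B=T*\mathcal W$, Lemma 2.2 puts $\mathrm{Whit}(\Delta_{\mu'}*B)$ in degrees $\le\sum(m_i-1)=e-u$. So each contribution lies in degrees $\le e-2u$. The computation works in families over the corresponding stratum of $\mathrm{Div}^e$, and gives complexes of local systems there. That stratum is smooth of dimension $u$, so the integral lies in degrees $\le e$. ∎

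The Whittaker coefficient of $\mathrm{Eis}(B)$ vanishes if the subbundle has positive degree. In degree zero it equals $\mathrm{Whit}_M(B)$, by Rodier's heredity theorem. Lemma 3.1 therefore gives a natural projection
$$\mathrm{res}\colon\mathrm{Hom}(U*\mathcal W,\mathrm{Eis}\,B)\to\mathrm{Hom}(U|_M*\mathcal W_M,B),\tag{3.3}$$
compatible with fusion and Weil group actions. It is an isomorphism if $B$ has first degree $d$ and $U$ has weights $\le d$.

Put
$$\mathsf E_d=\mathrm{Eis}(A^d\boxtimes\mathcal W),\qquad \mathsf E_d^\sharp=\mathrm{Eis}(\mathcal W\boxtimes A^d).$$
Applying (3.3) to the regular representation gives a $G$-equivariant map
$$\mathrm{res}\colon H^0\big(\overline{c(\mathsf E_d)}\big)\to\iota_*\mathcal O(d).\tag{3.4}$$
This map is $\mathcal O(Z^1)$-linear. Indeed, a matrix coefficient of $\gamma\in W^0$ acts on both sides by creating a leg labelled $V$, applying $\gamma$ to it, and fusing.

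## 4. Laumon's construction

**Lemma 4.1.** *Every $H\in D(\mathrm{Bun}'_r)$ has a functorial filtration with two kinds of graded pieces. For each component of the space of dominant types there is a piece $\int_\lambda P_\lambda\otimes\mathrm{Whit}_\lambda(H)$. The other pieces vanish if $H=\pi^*B$ with $B$ cuspidal. The filtration of $P_\lambda$ has $P_\lambda$ as its only piece.*

*Proof.* Stratify by the degree of the divisor $D_1$ of the section. On a stratum, $\mathcal E$ is an extension of a bundle $\mathcal E'$ by $\mathcal O(D_1)$. The Fourier transform replaces this extension by a map $\mathcal O(D_1)\to\mathcal E'$. Separate the zero map by excision, and repeat on its complement.

Meeting the zero map at step $i$ gives a functor that factors through the constant term for $\mathrm{GL}_i\times\mathrm{GL}_{r-i}$. Otherwise we reach the space of dominant types. There the iterated transform is $\mathrm{Whit}_\lambda$, and the inverse transform of a skyscraper is $P_\lambda$. ∎

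We need these pieces to be glued over $\mathrm{Div}^d$. Call a sheaf on $\mathrm{Div}^d\times\mathrm{Bun}'_r$ a *Whittaker family* if its fibre at each geometric point $D$ is generated by the $P_\lambda$ with $|\lambda|=D$.

**Lemma 4.2.** *On the stable subcategory of $D(\mathrm{Bun}_r')$ generated by integrals of Whittaker families, there is an exact functor $\mathrm{Sp}$ to Whittaker families with $\int\mathrm{Sp}(H)\cong H$ and $\mathrm{Sp}(\int\mathcal H)\cong\mathcal H$.*

*Proof.* Let $\mathrm{Coh}_i'$ classify flat coherent sheaves of generic rank $i$ and degree $d$ with an injective section. For the universal sheaf $\mathcal F$ of generic rank $i$, we have $\mathrm{Coh}'_{i+1}=\mathbf E(\mathcal F)$, and $\mathrm{Coh}'_i$ is open in $\mathbf H(\mathcal F)$. Extensions by zero and inverse Fourier transforms give a fully faithful functor
$$\Theta\colon D(\mathrm{Coh}'_1)\to D(\mathrm{Coh}'_r).$$
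The divisor of the section gives a map $\mathrm{Coh}_1'\to\mathrm{Div}^d$. On the image of $\Theta$, define $\mathrm{Sp}$ by pushing forward along the graph of this map.

It suffices to show that $P_\lambda$, extended by zero to $\mathrm{Coh}'_r$, is the image under $\Theta$ of a sheaf supported over $|\lambda|$. For then every Whittaker family comes from a sheaf supported on the graph.

The $i$-th transform of $P_\lambda$ integrates $\psi_\lambda\otimes\psi_J^{-1}$ over bundles $\mathcal E\in\mathrm{Bun}_N^\lambda$ together with a map $J_{i+1}\to\mathcal E$ that extends the given section and is injective on $J_i$. Say that the flags *agree up to* $j$ if $J_j$ maps to $\mathcal E_j$ compatibly with the flags, inducing the canonical sections of the $\mathcal O(D_m)$ for $m\le j$.

Consider the stratum where they agree up to some $j\le i$ but not up to $j+1$. Fix $J_j\subset\mathcal E_j$, and fix $\mathcal E/J_j$ with all its induced data. The remaining choices form a torsor under the stack of extensions of $\mathcal E/\mathcal E_j$ by $J_j$. The character on it is given by the difference of the two sections of $\mathcal E/\mathcal E_j$, which is nonzero. So this stratum contributes zero.

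Where the flags agree throughout, $J_{i+1}\to\mathcal E$ is injective. For $i=r-1$ its divisor is $|\lambda|$. ∎

For an étale locally constant sheaf $L$ of finite rank on $\mathrm{Div}^1$, put
$$\mathcal L_d(L)=\operatorname*{colim}_{I\to J}\ \sigma_{J!}\big(\mathrm{Sym}^IL\otimes\omega_{(\mathrm{Div}^1)^J}\big),$$
where $\sigma_J\colon(\mathrm{Div}^1)^J\to\mathrm{Div}^d$ is the weighted sum. Let $\Gamma^{(d)}L$ be the subsheaf of $S_d$-invariants in $\sigma_*L^{\boxtimes d}$, where $\sigma$ is the sum map on $(\mathrm{Div}^1)^d$.

**Lemma 4.3.** *We have $\mathcal L_d(L)\cong\Gamma^{(d)}L[2d]$. The sheaf $\Gamma^{(d)}L$ has stalk $\bigotimes\Gamma^{m_i}L_{x_i}$ at $\sum m_ix_i$, and has no nonzero sections supported on non-reduced divisors.*

*Proof.* The second sentence is clear from the definition. So is the first in characteristic zero, where symmetric algebras are free commutative algebras.

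In characteristic $\ell$, Verdier duality turns the colimit into the limit of the $\sigma_{J*}\Gamma^I(L^\vee)$. This bounded below totalization can be computed on stalks, and equals $\Gamma^{(d)}L^\vee$ by the Yoneda lemma.

Étale locally on $\mathrm{Div}^d$, the sheaf $L$ is constant on the universal divisor. Then $\Gamma^{(d)}L^\vee$ is a sum of direct images of constant sheaves along proper maps $\prod\mathrm{Div}^{d_i}\to\mathrm{Div}^d$ with smooth source. Consequently the dual of the norm map $\sigma_*(L^\vee)^{\boxtimes d}\to\Gamma^{(d)}L^\vee$ identifies the Verdier dual of $\Gamma^{(d)}L^\vee$ with $\Gamma^{(d)}L[2d]$. We conclude because Verdier duality is conservative. ∎

Define the averaging functor, on $\mathrm{Bun}_n$ or $\mathrm{Bun}_n'$, by
$$\mathrm{Av}^d(B)=\operatorname*{colim}_{I\to J}\int_{(\mathrm{Div}^1)^J}T_{\mathrm{Sym}^I(V\otimes\varphi^\vee)}(B)\otimes\omega .$$
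On $\mathrm{Bun}_n$ these integrals are Weil group homology [FS, IX.1]. Hence $\mathrm{Av}^d(B)=\mathcal R_d*B$ by (2.2).

The same colimit defines the kernel of $\mathrm{Av}^d$ as a sheaf on the Hecke stack over $\mathrm{Div}^d$. Its fibre at $\sum m_ix_i$ is the Satake image of the diagram that computes the stalk of $\mathcal L_d(V\otimes\varphi^\vee)$. Schur algebras have finite global dimension, so this colimit can be computed on underlying complexes. The fibre is therefore $\bigotimes\Gamma^{m_i}(V\otimes\varphi^\vee)[2d]$.

By the Cauchy filtration [ABW] and Lemma 3.4, $\mathrm{Av}^d(P_0)$ is the integral of a family over $\mathrm{Div}^d$ whose fibre at $D$ is filtered by
$$P_\lambda\otimes\Delta_\lambda(\varphi^\vee)[2d],\qquad|\lambda|=D.\tag{4.1}$$

**Theorem 4.4.** *For $d>0$ we have $\mathrm{Av}^d(P_0)\cong\pi^*A^d[2d]$ on $\mathrm{Bun}'_r$.*

*Proof.* Put $H=\mathrm{Av}^d(P_0)$. It is supported on bundles with slopes $\geq0$. For $n=r$, the complex $\mathcal R_d$ vanishes off the component of $\varphi$. So $\pi_!H=\mathcal R_d*\mathcal W$ is supported on the semistable locus.

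*Step 1: $H$ is supported on bundles with positive slopes.* Let $\mathcal E=\mathcal E_+\oplus\mathcal O^m$ with $\mathcal E_+$ positive and $m>0$. The stalk of $H$ at $(\mathcal E,v)$ is an integral over flagged $J\subset\mathcal E$ with first vector $v$.

Suppose $v\in H^0(\mathcal E_+)$. Stratify by the largest $j$ with $J_j\subset\mathcal E_+$, and fix $J_j$. The connected group $\mathrm{Hom}(\mathcal O^m,\mathcal E_+)$ acts on the resulting fibre, and acts trivially on its cohomology. Its subgroup $\mathrm{Hom}(\mathcal O^m,J_j)$ fixes every point and acts on every stalk by a nontrivial character. So the cohomology vanishes.

The remaining sections form a single $\mathrm{Aut}(\mathcal E)$-orbit $H^0(\mathcal E_+)\times(E^m\smallsetminus0)$, and $H$ is constant along the first factor. Since $\pi_!H$ vanishes at $\mathcal E$, so does $H$ on this orbit.

*Step 2: the map.* Evaluation $\mathcal R_d\to\mathcal O(d)$ gives a map $\pi_!H\to A^d$. Over the positive locus, $\pi$ is smooth of dimension $d$. By adjunction we obtain $f\colon H\to\pi^*A^d[2d]$.

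By Lemmas 4.1 and 4.2, $f$ is the integral of a map $\mathrm{Sp}(f)\colon\mathcal H\to\mathcal H'$ of Whittaker families. The fibres of both have graded pieces (4.1) for the filtration of Lemma 4.1. The multiplicities are finite free $S$-modules, so we may specialize $\varphi$ and $A^d$ at a closed point of $\mathrm{Spec}\,S$.

*Step 3: reduced divisors.* Over the locus of reduced divisors there is only one dominant type. There $\mathrm{Sp}(f)$ is given by a map between local systems with fibre $(\varphi^\vee)^{\otimes d}$.

The cycle class of a reduced divisor gives a map $(\varphi^\vee)^{\otimes d}\otimes T_V^dP_0\to H$. Its composite with $f$ is adjoint to the canonical injection
$$(\varphi^\vee)^{\otimes d}\to H^0\mathrm{Hom}(T_V^d\mathcal W,A^d).$$
A vector in the kernel local system would have zero image under this composite. So $\mathrm{Sp}(f)$ is an isomorphism over the reduced divisors.

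*Step 4: all divisors.* Tensor $\mathrm{Sp}(f)$ with $\pi^*A^d$ and integrate over $\mathrm{Bun}_r'$. By (4.1) and Lemma 3.4, this gives a map between complexes on $\mathrm{Div}^d$ concentrated in degree $-2d$.

By the Hecke property of $A^d$, the source is $\mathcal L_d(\varphi^\vee\otimes\varphi^\vee)$. Lemma 4.3 and Step 3 show that the map is injective. On each stalk it is a filtered map, and the graded pieces on both sides have dimension $(\dim\Delta_\lambda)^2$. It is therefore an isomorphism on graded pieces. Hence $\mathrm{Sp}(f)$ is an isomorphism, and so is $f$. ∎

**Theorem 4.5.** *For $r<n$ and $d>0$ there is an exact triangle*
$$\mathcal R_d*\mathcal W\to\mathsf E_d\to\mathsf E_d^\sharp[2d].$$

*Proof.* The sheaf $\mathrm{Av}^d(\mathcal W)$ is an integral over inclusions $J\subset\mathcal E$. Only partitions with at most $r$ parts occur in (4.1). So only the open locus where $J_s$ is saturated in $\mathcal E$ contributes.

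This locus is the open semi-infinite orbit. On it, the Satake sheaf of a polynomial functor is pulled back from its constant term. That is the sheaf of the same functor for $J/J_s\subset\mathcal E':=\mathcal E/J_s$, shifted by $ds$.

By Theorem 4.4, $\mathcal R_d*\mathcal W$ is therefore the integral of
$$\psi_{J_s}\otimes\psi\langle v,\epsilon\rangle\otimes A^d(\mathcal E')[2d+ds]$$
over flagged subbundles $J_s\subset\mathcal E$ and nonzero $v\in H^0(\mathcal E')$. Here $\epsilon$ is the induced extension of $\mathcal E'$ by $\mathrm{gr}_sJ$. The locus $v=0$ gives $\mathsf E_d^\sharp[2d]$. By excision, it remains to show that integration over all $v$ gives $\mathsf E_d$.

For $0\le i<s$, let $X_i$ classify bundles filtered with graded pieces
$$L_1,\dots,L_i,\ \mathcal E',\ L_{i+1},\dots,L_s,\qquad L_j=\mathcal O,$$
together with a splitting of the extension of $L_{i+1}$ by $\mathcal E'$. Using the splitting, every pair $L_j,L_{j+1}$ determines an extension, so $X_i$ carries a Whittaker character. Let $K_i$ be the direct image on $\mathrm{Bun}_n$ of its product with $A^d(\mathcal E')$.

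By Lemma 3.5, integration over $v$ forces $\epsilon$ to split. The splitting is unique because $\mathcal E'$ is positive. Before the overall shift, the result is $K_{s-1}[-2d]$.

The splittings in $X_i$ form an $H^0(\mathcal E')$-torsor. For $i>0$, integration over this torsor forces the extension of $\mathcal E'$ by $L_i$ to split, and the resulting closed substack is $X_{i-1}$. Thus $K_i=K_{i-1}[-2d]$. For $i=0$ we get $K_0=\mathsf E_d[ds-2d]$, since $\mathrm{Bun}_P$ has dimension $-ds$ on this component. The shifts add up to zero. ∎

## 5. Endomorphisms of the Whittaker sheaf

In this section and the next, assume that the conjecture holds over $k$ in all ranks $<n$. The case $n=1$ is covered by (C).

**Lemma 5.1.** *The triangles of Theorem 4.5, for $d>0$, can be chosen to form a triangle of graded $\mathfrak a$-modules. The middle term agrees with its saturation in positive degrees. The composite of $H^0\bar{\mathcal R}_d\to H^0\big(\overline{c(\mathsf E_d)}\big)$ with (3.4) is the evaluation map.*

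*Proof.* Let $b_d$ be the sum of $\mathcal O^s$ and the semistable bundle of rank $r$ and degree $d$. All three terms are supported on the open substack $\{b\le b_d\}$, in which $b_d$ is closed.

Restrict to $b_d$ and project to the summand over $\mathrm{Spec}\,S$. By (C), this gives a functor $\theta_d$ to $D(\mathrm{GL}_s(E),S)$. We normalize it so that its fully faithful right adjoint is $B\mapsto\mathrm{Eis}(A^d\otimes_SB)$. Both $\theta_d\mathsf E_d$ and $\theta_d\mathsf E_d^\sharp$ lie in degree $0$. So the first map of the triangle is the unit of the localization $\tau_{\ge0}\theta_d$.

For $B$ in degree $0$, formulas (2.2), (3.3) and (2.1) give
$$H^0\mathrm{Hom}\big(\mathcal R_d*\mathcal W,\mathrm{Eis}(A^d\otimes_SB)\big)=H^0\mathrm{Hom}_S(S\otimes\mathcal W,B).$$
By the Yoneda lemma, we may identify the localization with $\mathsf E_d$ so that the unit corresponds under (3.3) to evaluation. This gives the last claim.

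Let $\omega_r=(1^r,0^s)$. A modification bounded by $j\omega_r$ raises Harder–Narasimhan polygons by at most $j\omega_r$. It therefore takes $\{b\le b_d\}$ into $\{b\le b_{d+rj}\}$, and $\{b<b_d\}$ into $\{b<b_{d+rj}\}$. On the closed strata, the corresponding Hecke operators act by multiples of $\det V_1^{\,j}$, which are $t$-exact. So the localizations are compatible with the action of $\mathfrak a$, and their unit is a map of modules.

The action map $\mathfrak a_j*\mathsf E_d\to\mathsf E_{d+rj}$ induces an endomorphism of $S\otimes\mathcal W$ on the closed stratum. It is surjective, by naturality of (3.3), because maximal minors evaluate to generators of $\mathcal O(r)$. As $S\otimes\mathcal W$ is noetherian, it is an isomorphism.

Thus $\bigoplus_j\mathsf E_{d+rj}$ is the localization of the free module $\mathfrak a*\mathsf E_d$. The module in (3.2) is the same localization, and it is saturated. ∎

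Saturating gives a triangle $\mathcal G_d*\mathcal W\to\mathsf E_d\to\mathsf N_d$ for every $d>0$.

**Lemma 5.2.** *We have $c(\mathsf N_d)=0$, and $\mathrm{Hom}(\mathsf N_d,B)=0$ for every compact $B$.*

*Proof.* By (2.3), $\mathsf N_d$ is a sequential colimit of extensions of objects $U_{m,i}^\vee*\mathsf E_e^\sharp[2e-i]$, with $e\to\infty$ and $i$ bounded.

Apply a fixed Hecke operator and then $\mathrm{Whit}$. By Lemma 3.1, the result is filtered by complexes
$$\mathrm{Whit}\big(\mathrm{Eis}(U*\mathcal W\boxtimes A^f)\big)[2e-i],\qquad 0\le f\le e+O(1).$$
Here $U$ has degree $-f$, and becomes polynomial in the dual standard representation after a bounded twist by the determinant. By Lemmas 2.2 and 3.6, these complexes lie in degrees at most
$$f+(1-1/s)f-2e+O(1)\le -e/s+O(1).$$
So the colimit vanishes.

For the second claim, $U_{m,i}^\vee*\mathsf E_e^\sharp$ is filtered by sheaves $\mathrm{Eis}(U*\mathcal W\boxtimes A^f)$, with $U^\vee$ irreducible and polynomial of degree $f-d$. For large $f$, no bundle in the support of $B$ has a subbundle of rank $r$ and degree $f$. By second adjointness (B), the corresponding pieces have no maps to $B$.

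Only finitely many isomorphism classes of pieces remain, and they are compact. So $\mathrm{Hom}(\mathsf N_d,B)$ is a sequential limit of complexes in degrees $\ge2e-O(1)$, and it vanishes. ∎

**Theorem 5.3.** *The unit $\mathcal O\to c(\mathcal W)$ is an isomorphism. Hence $a$ is fully faithful, and $c(\mathsf E_d)=\mathcal G_d$ for $d>0$.*

*Proof.* Let $F$ be the cone of the unit. It vanishes on the irreducible locus by (C). By Lemma 5.2, $c(\mathsf E_d)=\mathcal G_d\otimes c(\mathcal W)$.

Let $d$ be large and let $U$ be tilting of weights $\le d$. Consider
$$\mathrm{Hom}(U,\mathcal G_d)\to\mathrm{Hom}(U,c(\mathsf E_d))\xrightarrow{\rm res}\mathrm{Hom}(U,\iota_*\mathcal O(d)).$$
The second map is an isomorphism, by (3.3) and induction. By Lemma 2.5(1), the restriction map from the first term to the third is also an isomorphism. All three terms lie in degree $0$, because $U|_M$ is tilting.

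The composite equals the restriction map. Indeed, by (3.4) both come from $\mathcal O$-linear maps $H^0\bar{\mathcal G}_d\to\iota_*\mathcal O(d)$. These agree on the image of $H^0\bar{\mathcal R}_d$ by Lemma 5.1, and that image is everything. So the first map is an isomorphism, and $\mathrm{Hom}(U,F\otimes\mathcal G_d)=0$.

By Lemma 2.5(2), $\iota^*F$ has weights $>0$. The automorphism $\mathcal E\mapsto\mathcal E^\vee$ preserves $\mathcal W$ and acts on parameters by duality. Applying the same conclusion to $\varphi^\vee$ shows that $\iota^*F$ has weights $<0$. Thus $\iota^*F=0$, and so $p_S^*F=0$. This holds for every $S$, and Lemma 2.6 gives $F=0$. ∎

## 6. Proof of the conjecture over a field

**Lemma 6.1.** *Every cuspidal sheaf lies over the irreducible locus. The category $D(\mathrm{Bun}_n)$ is generated by its irreducible part and the sheaves $\mathrm{Eis}(A^e\boxtimes B)$, for varying $S$, $e$ and compact $B$.*

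*Proof.* Let $H$ be cuspidal and lie over the reducible components. By Lemma 3.1 and Theorem 4.5, $\mathrm{Hom}(U\otimes\mathcal R_d,cH)=0$ for all $U$ and all $d>0$.

The object $\mathcal R_d$ is perfect, because $a(\mathcal R_d)$ is compact and $a$ is fully faithful. So $\mathcal R_d^\vee\otimes cH=0$, and therefore $\mathcal R_d\otimes cH=0$. Hence $p_S^*cH=0$ for all $S$, and $cH=0$ by Lemma 2.6.

We may assume that $H$ lives in a single degree, and twist it into positive degree. Lemmas 3.4 and 4.1 give $\pi^*H=0$, so $H=0$.

Thus the irreducible part and the Eisenstein series generate. The stated generators suffice, by induction on the rank of the first block and transitivity of $\mathrm{Eis}$. ∎

**Lemma 6.2.** *For all $e\in\mathbb Z$ and $U\in\mathrm{Rep}(\mathrm{GL}_s)$, the sheaf $\mathrm{Eis}(A^e\boxtimes U*\mathcal W)$ is built by finite extensions and retracts from objects $U'*\mathsf E_d[i]$ with $d>0$ and $i\ge-rs$. If $cB=0$, then $c\,\mathrm{Eis}(A^e\boxtimes B)=0$.*

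*Proof.* After twisting by a power of $\det V$, we may assume that $e>0$ and that $U$ is polynomial. Resolve $U$ on the left by products of $s$ divided powers, and apply (3.1) once for each factor. The second claim follows from Lemma 3.1 and from Lemma 3.6, transported by $\mathcal E\mapsto\mathcal E^\vee$. ∎

**Lemma 6.3.** *The functor $c$ is fully faithful on compact objects.*

*Proof.* Consider the objects $H$ for which the cone of $acH\to H$ has no maps to compact objects. They form a Hecke-stable localizing subcategory. It contains the irreducible part, and it contains the $\mathsf E_d$ by Lemma 5.2 and Theorem 5.3. By Lemma 6.2, it contains $\mathrm{Eis}(A^e\boxtimes acB)$ for every $B$.

By Lemma 6.1, it remains to treat $H=\mathrm{Eis}(A^e\boxtimes B)$ with $cB=0$. Then $cH=0$, so we must show that $H$ has no maps to compact objects. By (B), it suffices to prove
$$\mathrm{Hom}\big(B,\mathrm{Hom}(A^e,B_1)\otimes B_2\big)=0$$
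for compact $B_1,B_2$.

By induction, this is a Hom in $\mathrm{IndCoh}(\mathrm{Par}_s)$. The target is bounded below, and the source has zero image in $\mathrm{QCoh}(\mathrm{Par}_s)$. So it vanishes. ∎

**Lemma 6.4.** *If $H$ is compact, then $cH$ is coherent with nilpotent singular support.*

*Proof.* Put $\Phi_e(F)=c\,\mathrm{Eis}(A^e\boxtimes aF)$. By Lemma 6.2 and Theorem 5.3, $\Phi_e$ sends each representation $U$ to a complex with coherent cohomology in degrees $\le N+rs$. Hence
$$\Phi_e[N+rs]\ \text{ is right $t$-exact for every } e.\tag{6.1}$$

Lemma 6.2 also gives $c\,\mathrm{Eis}(A^e\boxtimes B)=\Phi_e(cB)$. For compact $B$, the complex $cB$ is coherent by induction. So it receives maps from perfect complexes with arbitrarily connective cones. Together with Lemma 6.1, this shows that $cH$ is bounded above with coherent cohomology.

Duality gives $\mathbb D(U*\mathcal W)=U'*\mathcal W$ for a representation $U'$ [FS, IX.2.2]. By Lemma 6.3,
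$$\mathrm{Hom}(U,cH)=\mathrm{Hom}(\mathbb DH,U'*\mathcal W)=\mathrm{Hom}(c\,\mathbb DH,U').\tag{6.2}$$
Since $c\,\mathbb DH$ is bounded above, $cH$ is bounded below. Finally, $\mathrm{End}(cH)=\mathrm{End}(H)$ is bounded, and Lemma 2.4 applies. ∎

**Lemma 6.5.** *There is a constant $C$, independent of $b$, such that $c\,i_{b!}^{\rm ren}Q$ and $c\,i_{b\sharp}^{\rm ren}Q$ lie in degrees $[-C,C]$ for every projective representation $Q$ of $G_b(E)$ of the fixed level.*

*Proof.* Fix compact sheaves $B_1,\dots,B_t$ whose ranks sum to $n$, and write $B(j)=\det^j*B$. We claim that
$$c\,\mathrm{Eis}\big(B_1(j_1)\boxtimes\dots\boxtimes B_t(j_t)\big)$$
is bounded above uniformly in the $j_i$. For $t=1$ this is Lemma 6.4. For $t>1$, Lemma 6.1 reduces us to $B_1=A^e$ or $B_1=\mathrm{Eis}(A^e\boxtimes B)$. The claim then follows from transitivity, (6.1) and induction on $n$.

Up to twisting, there are only finitely many semistable bundles of rank $\le n$. Apply the claim to the projective generators given by (D). By (B), this gives the upper bounds. Since $\mathbb D$ exchanges $i_{b!}^{\rm ren}$ and $i_{b\sharp}^{\rm ren}$, formula (6.2) gives the lower bounds. ∎

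**Theorem 6.6.** *The functor $c\colon D(\mathrm{Bun}_n,k)^\omega\to\mathrm{Coh}_{\rm Nilp}(\mathrm{Par}_n)$ is an equivalence.*

*Proof.* Let $\mathbb L$ be the ind-extension of this fully faithful functor, and let $\mathbb R$ be its right adjoint. Fix $F\in\mathrm{Coh}_{\rm Nilp}$. By Theorem 5.3, $c\,\mathbb RF=F$.

Call a sheaf $H$ *good* if $cH$ is bounded below and $\mathrm{Hom}(F,\mathbb LH)\to\mathrm{Hom}(F,cH)$ is an isomorphism. Compact sheaves are good. Good sheaves are closed under cones, and under filtered colimits along which $cH$ is uniformly bounded below.

It suffices to show that $\mathbb RF$ is good. For then the counit $\mathbb L\mathbb RF\to F$ has a section, so $F$ lies in the image of $\mathbb L$. Its preimage is compact, by full faithfulness.

*Step 1: compact inductions.* Let $K\subset G_b(E)$ be compact open, and let $\bar K$ be its quotient by an open normal pro-$p$ subgroup. For a finite-dimensional representation $\tau$ of $\bar K$, let $H_\tau$ be the projection of $i_{b!}^{\rm ren}\text{c-Ind}_K^{G_b(E)}\tau$ to our level.

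We claim that $cH_\tau\ge-C$. For fixed $U$, the complexes $\mathrm{Hom}(U,cH_\tau)$ have a common lower bound $m$, because $\bar K$ has finitely many irreducible representations. Embedding $\tau$ in a projective improves this bound to $\min(-C,m+1)$. Iterating proves the claim.

A projective resolution of $\tau$ and Lemma 6.5 now show that $cH_\tau$ is coherent. By Lemma 2.4, the complexes $\mathrm{Hom}(F,cH_{\tau'})$ are bounded, uniformly over all representations $\tau'$ of $\bar K$.

Truncating the resolution writes $H_\tau$ as a colimit of compact sheaves. The cones of their maps to $H_\tau$ are of the form $H_{\tau_j}[j]$. By the uniform bound, $\operatorname{colim}_j\mathrm{Hom}(F,cH_{\tau_j}[j])=0$. So $H_\tau$ is good.

*Step 2: arbitrary representations.* Let $\Pi$ be a smooth representation of $G_b(E)$. Tensor it with the cellular chain complex of the extended building. This gives a left resolution of length $\le n$ by representations compactly induced from compact open subgroups. By Step 1, $i_{b!}^{\rm ren}\Pi$ is good and $c\,i_{b!}^{\rm ren}\Pi\ge-C-n$. By extensions and colimits, the same holds for every complex $\Pi$ in degrees $\ge0$.

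*Step 3: the sheaf $\mathbb RF$.* For finitely generated projective $Q$ we have
$$\mathrm{Hom}(Q,i_b^{{\rm ren}*}\mathbb RF)=\mathrm{Hom}(c\,i_{b\sharp}^{\rm ren}Q,F).$$
By Lemma 6.5, the renormalized stalks of $\mathbb RF$ are therefore bounded below uniformly in $b$.

Write $\mathbb RF$ as the colimit of its extensions by zero from quasi-compact open substacks. By excision and Step 2, each term is good, and their images under $c$ are uniformly bounded below. Hence $\mathbb RF$ is good. ∎

This completes the induction on $n$.

## 7. Integral coefficients

**Theorem 7.1.** *Conjecture 1.1 holds over $\mathbb O$.*

*Proof.* Let $\varpi$ be a uniformizer. The functors $a$ and $c$ commute with extension of scalars. An object of an $\mathbb O$-linear category vanishes if its extensions to $\overline{\mathbb F}_\ell$ and $\overline{\mathbb Q}_\ell$ do. So Theorem 5.3 gives $c(\mathcal W)=\mathcal O$.

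Let $B$ be compact. Both fibres of $cB$ are coherent, so $cB$ is bounded. For each cohomology sheaf $H$ of $cB$, the sheaves $H/\varpi$, $H[\varpi]$ and $H[1/\ell]$ are coherent on the respective fibres.

Suppose some $H$ is not coherent, and take the one in lowest degree. Choose a coherent subsheaf $H'$ such that $Q=H/H'$ is $\varpi$-divisible and $\varpi$-power torsion. Then $Q[\varpi]$ is coherent and nonzero.

By (D), Lemma 2.3 and the choice of $H$, the module $H^0(\mathrm{Par}_n,U\otimes Q)$ is finitely generated over $\mathcal O(Z^1)^G$ for every $U$. Choose $U_0$ such that $U_0\otimes Q[\varpi]$ has a nonzero section, and put $U=U_0\otimes\mathrm{St}\otimes\mathrm{St}^\vee$. For large $\mathrm{St}$, Lemma 2.3 gives $H^1(U\otimes Q[\varpi])=0$. Then $H^0(U\otimes Q)$ is nonzero, divisible, torsion and finitely generated. This is impossible, so $cB$ is coherent.

Hom complexes between coherent complexes commute with extension of scalars, and singular support can be computed on the two fibres. Hence $c$ gives a fully faithful functor to $\mathrm{Coh}_{\rm Nilp}(\mathrm{Par}_n)$. Let $\mathbb L$ be its ind-extension.

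For either field $k$, the functor
$$\mathrm{IndCoh}_{\rm Nilp}(\mathrm{Par}_{n,\mathbb O})\otimes_{\mathbb O}k\to\mathrm{IndCoh}_{\rm Nilp}(\mathrm{Par}_{n,k})$$
is fully faithful. Its composite with $\mathbb L\otimes k$ is an equivalence by Theorem 6.6. So the counit of $\mathbb L$ is an isomorphism on both fibres, and hence is an isomorphism. Taking the union over all levels completes the proof. ∎

## 8. Applications

Embeddings of the following kind were conjectured by Hellmann [Hell] and Zhu [Zhu1]. For $\mathrm{GL}_n(E)$ with coefficients of characteristic zero, one was constructed in [BCHN].

**Theorem 8.1.** *For every $b\in B(\mathrm{GL}_n)$ there is a fully faithful functor*
$$D(G_b(E),\mathbb O)\hookrightarrow\mathrm{IndCoh}^{\rm qc}_{\rm Nilp}(\mathrm{Par}_n)$$
*that preserves compact objects and is compatible with excursion operators. For $b=1$ it sends the Gelfand–Graev representation to $\mathcal O$. In particular, the integral Hecke algebra of any open pro-$p$ subgroup of an inner form of $\mathrm{GL}_n(E)$ is the derived endomorphism algebra of a coherent complex on $\mathrm{Par}_n$.*

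*Proof.* Compose $i_{b!}^{\rm ren}$ with the equivalence of Theorem 7.1. ∎

**Theorem 8.2.** *Every $n$-dimensional parameter over $\overline{\mathbb F}_\ell$ or $\overline{\mathbb Q}_\ell$, semisimple or not, is the eigenvalue of a Hecke eigensheaf whose Whittaker coefficient is one-dimensional.*

*Proof.* Let $y\colon\mathrm{Spec}\,k\to\mathrm{Par}_n$ be the parameter. The projection formula makes $a(y_*k)$ an eigensheaf. By Theorem 5.3, its Whittaker coefficient is $\mathrm{Hom}(\mathcal O,y_*k)=k$. ∎

The last statement is the analogue modulo $\ell$, for $\mathrm{GL}_n$, of a conjecture in [HHS] and [Tak].

**Theorem 8.3.** *The category $D(\mathrm{Bun}_n,\overline{\mathbb F}_\ell)$ is the direct sum of its cuspidal and Eisenstein parts. These are the summands over the irreducible and the reducible parameters, respectively.*

*Proof.* Eisenstein series lie over the reducible components by Lemma 3.1. They generate that summand by Lemma 6.1. ∎
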